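\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\Sol}{\mathit{Sol}}
\newcommand{\ssupp}{\mathit{ss}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
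\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[A characterization of categories of microlocal sheaves]{A characterization of categories of microlocal sheaves,\\ with mirrors for all varieties over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which dg categories over $\Q$ are categories of sheaves on a Euclidean space with prescribed singular support. They are exactly the dualizable categories satisfying a countability condition and a finite-dimensionality condition. The singular support can always be taken to be a compact subset of a standard contact sphere. In particular, the $B$-model of every separated scheme of finite type over $\Q$ is a category of microlocal sheaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper characterizes the categories of sheaves with prescribed singular support, and deduces that every algebraic variety over $\Q$ has a mirror of this kind.

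In \cite{N1}, Nadler proposed microlocal sheaves along a Lagrangian cone in $\mathbb C^3$ as the Landau--Ginzburg $A$-model of $W=z_1z_2z_3$. His Arborealization Lemma rewrites microlocal sheaves on such a singularity as a category $\Sh_\Lambda(A)_c$ of compactly supported sheaves on an open ball $A$, with singular support in the link $\Lambda\subset S^*A$. In his example the link is a two-torus, and the category is the $B$-model of $\mathbb P^1\setminus\{0,1,\infty\}$. Microlocal mirrors have since been found for higher pairs-of-pants \cite{N2}, toric stacks \cite{Ku} (extending \cite{FLTZ}), and toric boundary divisors \cite{GS}. These constructions all start from toric combinatorics on the $B$-side.

Less is known about which categories can occur at all. They are always dualizable \cite{KSZ,Z}. Those attached to polarizable Weinstein manifolds satisfy dimension bounds \cite{BC}. For compact subanalytic Legendrians, a finiteness obstruction of Efimov \cite{E2} excludes even an elliptic curve (Remark~\ref{rem wild}). In the constructive direction, Lazarev--Sylvan \cite{LS} realize localizations at primes geometrically, and Efimov \cite{E1} shows that one category of sheaves on $\R$ generates all dualizable categories under colimits. We will allow arbitrary closed singular supports, and for these the question has a complete answer.

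We fix some terminology. A \emph{category} will mean a presentable dg category over $\Q$, unless it is visibly small. A functor is \emph{continuous} if it preserves colimits. An object is \emph{countable} if it is $\omega_1$-compact; in $\Mod_\Q$ this means that its cohomology has countable dimension. For a dualizable category $\cC$, the dual $\cC^\vee$ is the category of continuous functors $\cC\to\Mod_\Q$. Consider the following conditions.

\begin{itemize}
\item[(C)] For all countable $\varphi\in\cC^\vee$ and $y\in\cC$, the complex $\varphi(y)$ is countable.
\item[(F)] The identity functor of $\cC$ is obtained by finitely many shifts, cones and retracts from functors $\varphi(-)\otimes y$, with $\varphi\in\cC^\vee$ and $y\in\cC$ countable.
\end{itemize}

Condition (F) is a weak form of finite Hochschild dimension.

Let $\Sh(M)$ denote the category of all complexes of sheaves of $\Q$-vector spaces on a manifold $M$, with no finiteness imposed. For a closed conic $L\subset T^*M$, let $\Sh_L(M)$ consist of the $F$ with singular support $\ssupp(F)\subset L$. For a compact $\Lambda\subset S^*\R^n$, let $\Sh_\Lambda(\R^n)_c$ consist of the compactly supported $F$ whose singular codirections lie in $\Lambda$. Write $J^1\R^{n-1}\subset S^*\R^n$ for the codirections positive on a fixed vector. As a contact manifold this is the complement of a point in $S^{2n-1}$, so a compact subset of it is the link of a cone in $\mathbb C^n$.

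\begin{thm}[see Section~\ref{sect mirror}]\label{main thm}
For a category $\cC$, the following are equivalent.
\begin{enumerate}
\item $\cC\simeq\Sh_\Lambda(\R^n)_c$ for some $n$ and some compact $\Lambda\subset J^1\R^{n-1}$.
\item $\cC\simeq\Sh_L(\R^n)$ for some $n$ and some closed conic $L\subset T^*\R^n$.
\item $\cC$ is equivalent to a full subcategory of some $\Sh(\R^n)$ closed under limits and colimits.
\item $\cC$ is dualizable and satisfies {\rm(C)} and {\rm(F)}.
\end{enumerate}
Such a category is compactly generated if and only if $L$ can be chosen to be a subanalytic Lagrangian. In that case $\Lambda$ can be chosen inside a countable union of isotropic submanifolds.
\end{thm}

\begin{cor}\label{main cor}
Let $Y$ be a separated scheme of finite type over $\Q$. There are a subanalytic conic Lagrangian $L$, and a compact $\Lambda\subset J^1\R^{n}$ lying in a countable union of isotropic submanifolds, with
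$$
\QCoh(Y)\simeq\Sh_L(\R^n)\simeq\Sh_\Lambda(\R^{n+1})_c .
$$
The same holds for $\IndCoh(Y)$, and for modules over any smooth dg algebra with countable cohomology.
\end{cor}

Passing to compact objects realizes $\Perf(Y)$ and $\Coh(Y)$ as categories of wrapped sheaves. The scheme need not be smooth, proper, reduced or a complete intersection.

\begin{remark}\label{rem wild}
The Lagrangian $L$ is only locally of finite combinatorial type, and the strata of $\Lambda$ accumulate. This cannot be avoided. If $\Lambda$ is a compact subanalytic Legendrian, then $\Sh_\Lambda(\R^n)_c$ is closed under limits and colimits in the representations of a finite poset. Its identity is therefore a finite iterated cone of functors $\Hom(x,-)\otimes y$ with $x,y$ compact. If the category is $\QCoh(Y)$ with $Y$ smooth and projective, the class of the diagonal then comes from $K_0(Y)\otimes K_0(Y)$, which forces $h^{p,q}(Y)=0$ for $p\ne q$. This is the obstruction of \cite{E2}. Our theorem is analogous to Ferry's result that Wall's obstruction disappears when finite complexes are replaced by compacta \cite{Fe}.
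\end{remark}

\begin{remark}
We use the word ``mirror'' in the sheaf-theoretic sense of \cite{N1}. Our $n$ is much larger than $\dim Y$, and we do not produce a superpotential. For a coefficient field $k$ of characteristic zero, the categories $\Sh_L(\R^n;k)=\Sh_L(\R^n)\otimes\Mod_k$ are exactly the base changes of those in the theorem.
\end{remark}

The main implication is $(4)\Rightarrow(2)$. Section~\ref{sect pattern} shows that linear algebra problems indexed by posets of finite height are singular support conditions. Section~\ref{sect attach} encodes by such a problem the algebras over a pointed endofunctor. Section~\ref{sect real} builds every category as in (4) by finitely many applications of this operation.

\section{Pattern lemma}\label{sect pattern}

\subsection{Preliminaries}

All diagrams, limits and colimits are homotopy coherent. We use the results of \cite{KS} and \cite{GKS} for unbounded complexes, as justified by \cite{RoS}; see \cite[\S\S3--4]{Z}. In particular, $\Sh_L(M)\subset\Sh(M)$ is closed under limits and colimits.

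Call a category \emph{microlocal} if it is equivalent to some $\Sh_L(\R^n)$. Call it \emph{Lagrangian} if moreover $L$ can be taken subanalytic and Lagrangian. One may replace $\R^n$ by any real analytic manifold, by pushing forward along a closed analytic embedding \cite[Prop.~5.4.4]{KS}. Hence both classes are closed under finite products and countable powers.

For $\Sh_L(M)$ to be Lagrangian, it suffices that its objects have singular support in one closed conic subanalytic Lagrangian. Indeed, we may shrink $L$ to the closure of the union of their singular supports. This is the singular support of a single direct sum, so it is a subanalytic Lagrangian by \cite[Thm.~8.4.2]{KS}.

We record two facts about a coordinate $u$ and the inclusion $j$ of $\{u>0\}$. The first follows from the definition of singular support, and the second from \cite[Thm.~6.3.1]{KS}.
\begin{itemize}
\item[(H1)] Let $F$ be supported in $\{u\ge0\}$. If $-du\notin\ssupp(F)$ along $\{u=0\}$, then $F\simeq j_*j^*F$. If $du\notin\ssupp(F)$ along $\{u=0\}$, then $F\simeq j_!j^*F$.
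\item[(H2)] Let $G$ be a sheaf on $\{u>0\}$ with singular support in a constant closed convex cone $\kappa$ of covectors. The same holds for $j_*G$ if $du\in\kappa$, and for $j_!G$ if $-du\in\kappa$.
\end{itemize}

The \emph{cylinder} of a map of posets $g:S\to P$ is the poset $S\sqcup P$ in which $s<p$ whenever $g(s)\le p$. A functor out of it amounts to functors $F_S$, $F_P$ and a map $F_S\to g^*F_P$. In the \emph{upper cylinder} we declare instead $p<s$ whenever $p\le g(s)$, and the map is $g^*F_P\to F_S$. Finally, $h_p:P\to\Mod_\Q$ denotes the functor equal to $\Q$ on $\{q\ge p\}$ and zero elsewhere. It corepresents evaluation at $p$.

\subsection{Statement and proof}

Let $N$ be a Euclidean space.

\begin{defn}
A \emph{pattern} on $N$ consists of:
\begin{itemize}
\item a countable poset $P$ of finite height;
\item open sets $W_p\subset N$, with $W_p\subset W_q$ for $p\le q$;
\item a countable set of \emph{conditions} $(p,\nu,L)$, where $\nu\subset P_{>p}$ is finite, of size bounded independently of the condition, and $L\subset T^*W_p$ is closed and conic.
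\end{itemize}
A \emph{solution} is a functor $F:P\to\Sh(N)$ such that each $F(p)$ has zero stalks outside $W_p$, and for every condition
$$
\ssupp\big(\fib(F(p)\to\textstyle\lim_\nu F)|_{W_p}\big)\subset L .
$$
Solutions form a full subcategory $\Sol(P)\subset\Fun(P,\Sh(N))$. The pattern is \emph{tame} if one closed conic subanalytic Lagrangian in $T^*N$ contains $\ssupp(F(p)|_{W_p})$ for all $p$ and all solutions $F$.
\end{defn}

With $\nu=\emptyset$, a condition constrains the singular support of $F(p)$, and can force $F(p)=0$. With $L=\emptyset$, it can force an arrow to be an isomorphism over $W_p$, or a square to be cartesian.

\begin{lemma}[Pattern Lemma]\label{pattern lemma}
For any pattern, $\Sol(P)$ is microlocal. For a tame pattern, it is Lagrangian.
\end{lemma}

\begin{proof}
\emph{Step 1: local finiteness.} Exhaust $P$ by finite subsets $P_0\subset P_1\subset\cdots$. Let $P'$ consist of the pairs $(p,i)$ with $i\in\frac12\N$ and $p\in P_{\lfloor i\rfloor}$. Set $(p,i)\le(p',i')$ if $p\le p'$ and either $i=i'$, or $i\notin\N$ and $|i-i'|=\frac12$. Functors on $P'$ inverting the arrows $(p,i)\to(p,i')$ are compatible systems of functors on the $P_i$, that is, functors on $P$.

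Put $W_{(p,i)}=W_p$, impose these isomorphisms, and impose each old condition on one layer containing it. Replacing $P$ by $P'$, we may assume that each element is comparable to only finitely many others.

\emph{Step 2: subdivision.} The order complex $T$ of $P$ is now locally finite and finite-dimensional. Let $\cT$ be its poset of simplices, and put $W_\sigma=W_{\max\sigma}$. For $F:\cT\to\Sh(N)$, a simplex $\sigma$, and a finite set $\nu$ of vertices disjoint from $\sigma$, put
$$
\mu_{\sigma,\nu}(F)=\fib\Big(F(\sigma)\to\lim_{\sigma\subsetneq\tau\subset\sigma\cup\nu}F(\tau)\Big)\Big|_{W_\sigma}.
$$

The map $\max:\cT\to P$ is the localization at the inclusions that preserve the maximum. So $F$ descends to $P$ exactly when certain $\mu_{\sigma,\{v\}}(F)$ vanish, given that each $F(\sigma)$ vanishes off $W_\sigma$. In that case $\mu_{\{p\},\nu}(F)$ is the fiber appearing in a condition $(p,\nu,L)$, since limits are unchanged by subdivision of $\nu$. Thus $\Sol(P)$ consists of the $F$ on $\cT$ with $F(\sigma)$ vanishing off $W_\sigma$, subject to conditions
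\begin{equation}\label{eq cond}
\ssupp(\mu_{\sigma,\nu}(F))\subset L,
\end{equation}
in which $|\sigma|+|\nu|$ is bounded.

\emph{Step 3: passage to sheaves.} Number the vertices of $T$ by natural numbers, and place the vertex $v$ at $(v,v^2,\dots,v^r)\in\R^r$. Choose $r$ larger than $2\dim T$ and than all the numbers $2(|\sigma|+|\nu|)$. This embeds $T$ linearly as a closed, locally finite subcomplex. Let
$$
X=(N\times\R^r)\setminus\bigcup_\sigma\,(N\setminus W_\sigma)\times\bar\sigma .
$$
It is open, and it meets $N\times\sigma^\circ$ in $W_\sigma\times\sigma^\circ$.

Functors $\cT\to\Sh(N)$ are the same as sheaves on $N\times T$ whose restriction to each $N\times\sigma^\circ$ is pulled back from $N$. For $N$ a point, this is the usual description of sheaves constructible for a triangulation. That embedding has a left adjoint, so it stays fully faithful after tensoring with $\Sh(N)$. Its image is as stated, because any such sheaf is a finite extension of sums of sheaves $G\boxtimes\Q_{\sigma^\circ}$.

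By extension by zero, the functors with $F(\sigma)$ vanishing off $W_\sigma$ are therefore the sheaves on $X$, supported on $N\times T$, whose restriction to each $W_\sigma\times\sigma^\circ$ is pulled back from $W_\sigma$. We claim that these are the sheaves on $X$ with
\begin{equation}\label{eq constr}
\ssupp(F)\subset T^*N\times L_T,\qquad L_T=\bigcup_\sigma T^*_{\sigma^\circ}\R^r .
\end{equation}
They satisfy \eqref{eq constr} by the estimate for external products. Conversely, near a point of $\sigma^\circ$, every covector in $L_T$ annihilates the directions along $\sigma$. So \eqref{eq constr} makes $F$ locally constant in those directions, and its restriction to $W_\sigma\times\sigma^\circ$ is a pullback \cite[Props.~5.4.5, 2.7.8]{KS}.

\emph{Step 4: the conditions.} Fix $\sigma,\nu$ as in \eqref{eq cond}. The polynomial
$$
\prod_{v\in\sigma}(t-v)^2\prod_{v\in\nu}\big((t-v)^2-\tfrac14\big)
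$$
has degree less than $r$, so it defines an affine function $\ell$ on $\R^r$. This function is zero on $\sigma$, negative on $\nu$, and positive on all other vertices. Fix $x\in\sigma^\circ$. For $\tau\supset\sigma$, the covector $d\ell_x$ lies in $\ssupp(\Q_{\tau^\circ})$ only if $\ell\le0$ on $\tau$. It lies in $\ssupp(\Q_{\bar\tau})$ only if $\ell\ge0$ on $\tau$. Choose a small open conic neighborhood $O$ of $d\ell_x$ missing each of these finitely many closed sets that misses $d\ell_x$.

Work over the product of $W_\sigma$ with a neighborhood of $x$. Let $F_-$ be the restriction of $F$ to the subcomplex spanned by $\sigma\cup\nu$. There are natural maps
$$
F\longrightarrow F_-\longleftarrow\mu_{\sigma,\nu}(F)\boxtimes\Q_{\sigma^\circ}.
$$
The fiber of the first is a finite extension of sheaves $G\boxtimes\Q_{\tau^\circ}$ where $\tau$ has a positive vertex. The cone of the second is right Kan extended from the simplices $\sigma\subsetneq\tau\subset\sigma\cup\nu$. Hence it is a finite extension of sheaves $G\boxtimes\Q_{\bar\tau}$ where $\tau$ has a negative vertex.

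Both maps are thus isomorphisms microlocally on $T^*W_\sigma\times O$. On that set, $\ssupp(F)$ agrees with $\ssupp(\mu_{\sigma,\nu}(F))\times T^*_{\sigma^\circ}\R^r$. So \eqref{eq cond} holds if and only if $\ssupp(F)$ misses the open conic set $(T^*W_\sigma\setminus L)\times O$.

Removing all these open sets from \eqref{eq constr} leaves a closed conic $L'\subset T^*X$ with $\Sol(P)\simeq\Sh_{L'}(X)$. If the pattern is tame, with Lagrangian $L_0$, then every solution has singular support in the Lagrangian $L_0\times L_T$.
\end{proof}

\subsection{Toy applications}

In the following examples every $W_p$ equals $N$. The last two will be used in Section~\ref{sect attach}.

\begin{example}
Let $N$ be a point, and take the poset $o<v_1,v_2,v_3,v_4<v$. Require that $F(o)=0$ and that the six squares be cartesian. A solution is a complex $V$ with four maps $V_a\to V$ such that $V_a\oplus V_b\simeq V$ for $a\ne b$. This is the description of the pair-of-pants found in \cite{N1}.
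\end{example}

\begin{example}[Shifts]\label{ex shift}
Take elements $s_i<u_i^\pm<t_i$ for $i\in\Z$, with the further relations $s_{i+1}<t_i$. Require that $F(u_i^\pm)=0$, that each square be cartesian, and that $F(s_{i+1})\to F(t_i)$ be an isomorphism. Evaluation at $s_0$ identifies the solutions with $\Sh(N)$, and $F(s_i)\simeq F(s_0)[i]$.

To fix these identifications, let $b_i$ be the pushout of $h_{u_i^+}\leftarrow h_{t_i}\to h_{u_i^-}$. We use the natural maps
\begin{equation}\label{eq shift}
h_{s_i}\longleftarrow b_i\longrightarrow h_{t_i}[1]\longrightarrow h_{s_{i+1}}[1],
\end{equation}
each of which induces an isomorphism on maps into any solution.
\end{example}

\begin{example}[The diagonal]\label{ex diag}
Let $M=\R^n$ and $N=M\times M$, with projections $\pi_1,\pi_2$ and diagonal $\Delta$. Let $L\subset T^*M$ be closed and conic. We construct a finite pattern with solutions $\Sh_L(M)$. It has a least element $a$, a greatest element $g$, and an element $d$, and the solution attached to $F$ restricts on $a<d<g$ to the canonical maps
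$$
\pi_1^*F\longrightarrow\Delta_*F\longrightarrow\pi_2^!F .
$$

Suppose a sheaf $H$ is constant along a coordinate $v$. Consider cartesian squares starting at $H$ whose other vertices have singular support in
$$
\ssupp(\Q_{[0,\infty)}),\qquad\ssupp(\Q_{(-\infty,0]}),\qquad\ssupp(\Q_{\{0\}})
$$
in the variable $v$, with no constraint in the other variables. By (H1), these vertices are external products with the three indicated sheaves. Restricting to $v\ne0$ shows that the two arrows out of $H$ are the restrictions $H\to H_{\pm v\ge0}$. So the square is uniquely determined, and it ends at $H_{v=0}$.

Dually, consider cartesian squares ending at $H$, with open half-lines in place of closed ones. There is again a unique such square. It passes through $\Gamma_{\pm v\ge0}H$ and starts at $\Gamma_{v=0}H$.

Write points of $N$ as $(x,y)$, and put $v=y-x$. Require the value at $a$ to be $\pi_1^*F$ with $F\in\Sh_L(M)$, and the value at $g$ to be $\pi_2^!F'$ for some $F'$. Both are singular support conditions. Join $a$ to $d$ by $n$ consecutive squares of the first kind, for $v_1,\dots,v_n$ in the coordinates $(x,v)$. Join $d$ to $g$ by $n$ squares of the second kind, in the coordinates $(y,v)$. A solution is then a pair $F,F'$ with an isomorphism $\Delta_*F\simeq\Delta_*F'$, as desired. The pattern is tame if $L$ is a subanalytic Lagrangian.
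\end{example}

\section{Attaching lemma}\label{sect attach}

\subsection{Preliminaries}

Call a functor \emph{countable} if it is continuous and preserves countable objects. Call it \emph{bicontinuous} if it preserves limits and colimits. A bicontinuous functor $U$ has a left adjoint $U^\ell$, which is countable. If a category is generated by a set of countable objects, then all its countable objects are obtained from these by shifts, cones and countable sums.

Recall that $\Sh(N)$ is self-dual under $(H,F)\mapsto\Gamma_c(N,H\otimes F)$, and that continuous endofunctors of $\Sh(M)$ are given by kernels on $M\times M$; see \cite[\S2]{Z}.

A \emph{box} is a nonempty product of bounded open intervals with rational endpoints. Any sheaf $F$ on $N$ is the sheafification of the presheaf on boxes
$$
\widehat F(B)=\Gamma(\bar B,F).
$$

\begin{lemma}\label{lem count}
{\rm(i)} A sheaf $F$ is countable if and only if $\Gamma_c(B,F)$ is countable for every box $B$. In that case $\widehat F$ has countable values.

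{\rm(ii)} If $\cC$ is dualizable and satisfies {\rm(C)}, then every bicontinuous $U:\cC\to\Sh(N)$ is countable.
\end{lemma}

\begin{proof}
(i) The sheaves $\Q_B$ are countable generators, and each $\Gamma_c(B',\Q_B)$ is finite-dimensional. This gives one direction. Conversely, $\Gamma(\bar B,F)$ is a finite iterated cone of complexes $\Gamma_c(B',F)$. If these are countable, then $\widehat F$ is a countable colimit of shifted representable presheaves, so $F$ is countable.

(ii) Precomposition with $U$ has a continuous right adjoint, namely precomposition with $U^\ell$. Hence $\Gamma_c(B,U(-))\in\cC^\vee$ is countable. Apply (C) and (i).
\end{proof}

Call a diagram $E:P\to\Sh(N)$ \emph{bounded} if its cohomology sheaves vanish outside one finite range of degrees.

\begin{lemma}\label{lem res}
Let $P$ be a countable poset of finite height, and $E:P\to\Sh(N)$ a bounded diagram of countable sheaves. Then $\widehat E$ is represented by a bounded complex of presheaves that is free on a countable basis. Each basis element $\alpha$ has a label $(p_\alpha,W_\alpha)$ with $W_\alpha$ a box, and contributes $h_{p_\alpha}\otimes\Q_{W_\alpha}$ to $E$. Its differential is a finite combination of elements $\beta$ with $p_\beta\le p_\alpha$ and $W_\beta\supset W_\alpha$.

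A given section $e:\Q_N\to E(a)$ can be represented by one additional closed basis element, with label $(a,N)$.
\end{lemma}

\begin{proof}
The abelian category of $P$-diagrams of presheaves on boxes has finite global dimension; compare \cite{Mi}. Indeed, passing to diagrams on a poset of height $h$ raises global dimension by at most $h$, by the bar resolution. A finite chain raises it by at most one. A countable chain raises it by at most two, because every diagram is a sequential colimit of left Kan extensions from finite subchains, and these Kan extensions are exact. Finally, boxes form an upward closed subset of a finite product of countable chains. Presheaves on boxes extend to that product, and restriction preserves projectives.

Now $\widehat E$ has bounded, countable cohomology. So it has a bounded resolution by countably generated projectives, and these can be made free by the Eilenberg swindle. For the last assertion, resolve instead the cone of the map to $\widehat E$ from $h_a$ tensored with the constant presheaf.
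\end{proof}

The next lemma is the implication $(3)\Rightarrow(4)$. Its countability argument is in the spirit of Krause's study of smashing localizations \cite{Kr}.

\begin{lemma}\label{lem nec}
A full subcategory $\cC\subset\Sh(\R^n)$ closed under limits and colimits is dualizable and satisfies {\rm(C)} and {\rm(F)}.
\end{lemma}

\begin{proof}
By \cite{RaS}, $\cC$ is presentable and the inclusion $\iota$ has a left adjoint $\lambda$. As a retract of $\Sh(\R^n)$, it is dualizable.

By Lemma~\ref{lem res}, the kernel $\Q_\Delta$ is a bounded complex of countable sums $\bigoplus_i\Q_{B_i\times B_i'}$. Each such sum is a retract of $(\bigoplus_i\Q_{B_i})\boxtimes(\bigoplus_i\Q_{B'_i})$. This proves (F) for $\Sh(\R^n)$. Precomposing with $\iota$ and postcomposing with $\lambda$ proves it for $\cC$.

The categories $\cC$ and $\cC^\vee$ are generated by the countable objects $\lambda\Q_B$ and $\Gamma_c(B,\iota(-))$. So for (C) it suffices to show that $G=\iota\lambda\Q_B$ is a countable sheaf. Let $\epsilon:\Psi\to\Id$ be the fiber of $\Id\to\iota\lambda$. Then $\cC$ is the kernel of the continuous functor $\Psi$, and $\Psi\epsilon$ is an isomorphism.

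Call a functional $\Gamma_c(H\otimes-)$ \emph{finite} if $H$ is the sheafification of a perfect presheaf on boxes. There are countably many finite functionals up to isomorphism, and they are countable functors. Every continuous functional is a filtered colimit of them.

Write $G$ as an $\omega_1$-filtered colimit of countable sheaves $G_i$ under $\Q_B$. For finite $\varphi$, the image of $H^*\varphi(\Psi G_i)\to H^*\varphi(G_i)$ is countable. It dies in $H^*\varphi(G)$, since $\Psi G=0$. Hence all these images die in a single later $G_{i'}$. Iterating and taking the colimit gives a factorization $\Q_B\to G'\to G$ with $G'$ countable and $H^*\varphi(\epsilon_{G'})=0$ for all finite $\varphi$.

This vanishing then holds for all continuous $\varphi$. Take for $\varphi$ a stalk of $\Psi(-)$. Since $\Psi\epsilon$ is an isomorphism, we find $\Psi G'=0$. So $G'\in\cC$, and the universal property of $G$ makes it a retract of $G'$.
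\end{proof}

\subsection{Bounded kernels}

The following lemma realizes a complex by a poset. It uses the rational Hurewicz theorem, which is why we work over $\Q$.

\begin{lemma}\label{lem bounded}
Let $P$ be a pattern on $N$ with all $W_p=N$. Let $E:P\to\Sh(N)$ be a bounded diagram of countable sheaves, and $e:\Q_N\to E(a)$ a section. Consider the category of triples
$$
A\in\Sh(N),\qquad\cG\in\Sol(P),\qquad f:E\otimes A\to\cG,
$$
such that $f\circ e:A\to\cG(a)$ is an isomorphism. It is the category of solutions of a pattern, which is tame if $P$ is.
\end{lemma}

\begin{proof}
Adjoin to $P$ a least element $o$, with the condition $\cG(o)=0$. This does not change $\Sol(P)$.

Represent $E$ and $e$ as in Lemma~\ref{lem res}. Choose $s$ so that, for some $c\ge2$, the basis elements of $E[s]$ have homological degrees $|\alpha|\in[c,2c-2]$. Write $\beta\prec\alpha$ for the transitive closure of the relation ``$\beta$ occurs in $d\alpha$''. Each $\alpha$ has finitely many predecessors.

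\emph{Step 1: a poset with cellular complex $E[s]$.} We build a poset $R=\{*\}\sqcup\coprod_\alpha R_\alpha$ by induction on degree. Put $R_{\prec\alpha}=\{*\}\sqcup\coprod_{\beta\prec\alpha}R_\beta$. Inductively, its nerve has the homotopy type of a pointed CW complex with one $|\beta|$-cell for each $\beta\prec\alpha$, and with rational cellular differential $d$.

This complex is $(c-1)$-connected, and $d\alpha$ is a cycle of degree less than $2c-2$. By the rational Hurewicz theorem, a nonzero multiple of $d\alpha$ is spherical. Rescale $\alpha$ so that $d\alpha$ itself is. By simplicial approximation, it is represented by a map of posets
$$
g_\alpha:S_\alpha\to R_{\prec\alpha},
$$
where $S_\alpha$ is the face poset of a triangulated $(|\alpha|-1)$-sphere.

Form the cylinder of $g_\alpha$, and add an element $c_\alpha$ above all of $S_\alpha$. Put $R_\alpha=S_\alpha\sqcup\{c_\alpha\}$. On nerves this is the mapping cone of $g_\alpha$, so the induction continues. An ascending chain in $R$ meets the sets $R_\alpha$ in order of strictly decreasing degree. Hence $R$ has finite height.

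Put $W_*=N$ and $W_z=W_\alpha$ for $z\in R_\alpha$. Define $\rho:R\to P$ by
$$
\rho(*)=o,\qquad\rho(c_\alpha)=p_\alpha,\qquad\rho|_{S_\alpha}=\rho\circ g_\alpha .
$$
Both $W$ and $\rho$ are order-preserving.

The left Kan extension along $\rho$ of $z\mapsto\Q_{W_z}$ is the sheafification of the presheaf of chains on
$$
R(p,B)=\{z\in R\mid\rho(z)\le p,\ B\subset W_z\}.
$$
Consider the effect of adding $R_\alpha$. If $B\not\subset W_\alpha$, then $R(p,B)$ is unchanged. If $B\subset W_\alpha$ but $p_\alpha\not\le p$, it gains part of the cylinder, which retracts along $g_\alpha$. In the remaining case it gains the whole cell.

So the filtration of reduced chains by degree has free graded pieces, each concentrated in its own degree, with one generator of label $(p_\alpha,W_\alpha)$ for each $\alpha$. The reduced chains are therefore equivalent to the associated cellular complex, whose differential is $d$. We obtain a triangle
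\begin{equation}\label{eq kan}
h_o\otimes\Q_N\longrightarrow\rho_!(z\mapsto\Q_{W_z})\longrightarrow E[s].
\end{equation}

\emph{Step 2: the map $f$.} Let $P^\sharp=R\sqcup P\sqcup\{a'\}$ be the union of the cylinders of $\rho$ and of the constant map $R\to\{a'\}$, with $W_{a'}=N$. Keep the conditions of $P$. For each $z\in R$, require $F(z)\to F(a')$ to be an isomorphism over $W_z$.

Write $F(a')=A[-s]$. The new conditions say that $F|_R$ is the diagram $z\mapsto\Q_{W_z}\otimes A[-s]$. Thus a solution consists of $A$, of $\cG\in\Sol(P)$, and of a map from this diagram to $\rho^*\cG$. By \eqref{eq kan} and $\cG(o)=0$, the last datum is a map $f:E\otimes A\to\cG$.

\emph{Step 3: invertibility of $f\circ e$.} Let $\Sigma=\{*\}\sqcup R_e$, whose nerve is homotopy equivalent to an $s$-sphere. The diagram $\rho^*\cG|_\Sigma$ equals $\cG(a)$ at $c_e$ and zero elsewhere, so its limit is $\cG(a)[-s]$. The finite subposet $Q=\Sigma\sqcup\{o,a,a'\}$ of $P^\sharp$ is the union of two cylinders along $\Sigma$. This gives
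$$
\textstyle\lim_QF\simeq\fib\big(A[-s]\to\lim_\Sigma\rho^*\cG\big)\simeq\fib(f\circ e)[-s].
$$

It remains to impose $\lim_QF=0$. Form the upper cylinder of $Q\subset P^\sharp$, with new elements $y_q$, and require each $F(q)\to F(y_q)$ to be an isomorphism. Add an element $w$ below all the $y_q$, and require $F(w)=0$. Give the new elements the open set $N$. These additions do not change the category of solutions. Now impose the condition $(w,\{y_q\}_{q\in Q},\emptyset)$.

Over its open set, every value of a solution is zero or a shift of a value of $\cG$. So tameness is preserved.
\end{proof}

\subsection{Statement and proof}

Let $\Phi$ be a continuous endofunctor of a category $\cB$, and $\eta:\Id\to\Phi$ a natural transformation. Define $\Alg(\Phi,\eta)$ to be the category of triples
$$
F',F\in\cB,\qquad f:\Phi F'\to F,
$$
such that $f\circ\eta:F'\to F$ is an isomorphism. Equivalently, an object is an $F$ with a chosen retraction of $\eta_F$. Limits and colimits are computed on $F'$ and $F$.

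\begin{lemma}[Attaching Lemma]\label{attach lemma}
If $\cB$ is microlocal and $\Phi$ is countable, then $\Alg(\Phi,\eta)$ is microlocal. If $\cB$ is Lagrangian, then so is $\Alg(\Phi,\eta)$.
\end{lemma}

\begin{proof}
Write $\cB=\Sh_L(M)$ with $M=\R^n$, with inclusion $\iota$ and left adjoint $\lambda$. By Lemmas~\ref{lem count} and~\ref{lem nec}, the functor $\iota\Phi\lambda$ is countable. Write it as $\pi_{2!}(K\otimes\pi_1^*(-))$ for a kernel $K$ on $N=M\times M$. Then $K$ is countable, since $\Gamma_c(B\times B',K)=\Gamma_c(B',\iota\Phi\lambda\Q_B)$. The composite $\Id\to\iota\lambda\to\iota\Phi\lambda$ gives a map $\Q_\Delta\to K$.

The kernel $K$ may be unbounded, so we cut it into bounded pieces. The presheaf $\widehat{\Q_\Delta}$ lies in degree zero. Represent $\widehat{\Q_\Delta}\to\widehat K$ by a chain map to a complex of presheaves with countable values, and sheafify. The terms $K^i$ and cocycles $Z^i$ of the resulting complex are countable sheaves. Let $K_{(i)}$ be the complex $K^i\to Z^{i+1}$, placed in degrees $0$ and $1$. Then $K$ is the colimit of the infinite zigzag
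$$
\cdots\longrightarrow K_{(i)}[-i]\longleftarrow Z^{i+1}[-i-1]\longrightarrow K_{(i+1)}[-i-1]\longleftarrow\cdots,
$$
and $\Q_\Delta\to K$ factors through $K_{(0)}$.

Let $P$ be the union of the patterns of Examples~\ref{ex shift} and~\ref{ex diag}, with $s_0$ identified with $g$. Then $\Sol(P)\simeq\cB$. Using \eqref{eq shift}, let $E_K$ be the colimit of the zigzag
$$
\cdots\longrightarrow h_{s_i}\otimes K_{(i)}\longleftarrow b_i\otimes Z^{i+1}[-1]\longrightarrow h_{s_{i+1}}\otimes K_{(i+1)}\longleftarrow\cdots .
$$
It is the cone of a map between countable sums of uniformly bounded diagrams. So it is a bounded diagram of countable sheaves. Comparing the two zigzags gives
$$
\Hom(E_K\otimes A,\cG)\simeq\Hom(K\otimes A,\cG(g)),
$$
naturally in $A\in\Sh(N)$ and $\cG\in\Sol(P)$. Let $E$ be the colimit of
$$
h_a\otimes\Q_N\longleftarrow h_d\otimes\Q_N\longrightarrow h_d\otimes\Q_\Delta\longleftarrow h_g\otimes\Q_\Delta\longrightarrow E_K,
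$$
and let $e$ be the section of $E(a)$ given by the first term.

Apply Lemma~\ref{lem bounded} to $P$, $E$ and $e$. In a triple $(A,\cG,f)$, the solution $\cG$ corresponds to some $F\in\cB$. Since $A\simeq\cG(a)$ and $\pi_1^*$ is fully faithful, we may write $A=\pi_1^*F'$ with $F'\in\cB$. The functor $\Hom(-\otimes A,\cG)$ takes the first four terms of the last display to
$$
\Hom(\pi_1^*F',\pi_1^*F),\quad\Hom(\pi_1^*F',\Delta_*F),\quad\Hom(\Delta_*F',\Delta_*F),\quad\Hom(\Delta_*F',\pi_2^!F).
$$
By adjunction each is $\Hom(F',F)$, compatibly with the maps between them. Therefore
$$
\Hom(E\otimes A,\cG)\simeq\Hom(K\otimes\pi_1^*F',\pi_2^!F)\simeq\Hom(\Phi F',F),
$$
naturally in $F'$ and $F$. Under this isomorphism, composition with $e$ becomes composition with $\eta$. So the category of triples is $\Alg(\Phi,\eta)$, and the Pattern Lemma completes the proof.
\end{proof}

\section{Realization}\label{sect real}

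\subsection{Background}

We use the following standard facts about a dualizable category; see \cite{E1,KNP}. Every countable object is the colimit of a sequence of compact morphisms. In the compactly generated case, it is the colimit of a sequence of compact objects. Every compact morphism is a composite of two compact morphisms. Finally, if $x=\colim x_i$ along compact morphisms, then
\begin{equation}\label{eq compact}
\Hom\Big(x,\bigoplus_jy_j\Big)\simeq\lim_i\bigoplus_j\Hom(x_i,y_j).
\end{equation}

The next statement is a form of Efimov's Urysohn lemma \cite{E1}.

\begin{lemma}\label{lem urysohn}
Let $\cC$ be dualizable and $\varphi\in\cC^\vee$ countable. There is a bicontinuous $U:\cC\to\Sh(\R)$ with $\varphi\simeq\Gamma_c(\R,U(-))[1]$. If $\cC$ is compactly generated, $U$ can be chosen with values locally constant on $\R\setminus\Z$.
\end{lemma}

\begin{proof}
Write $\varphi=\colim_{i\in\N}\varphi_i$ along compact morphisms. Factoring repeatedly, extend this sequence to a diagram $\varphi_q$ indexed by the dyadic rationals $q\ge0$, with $\varphi_q\to\varphi_{q'}$ compact for $q<q'$. In the compactly generated case, take the $\varphi_i$ compact and $\varphi_q=\varphi_{\lfloor q\rfloor}$. Define a continuous functor by the coend
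$$
U(x)=\int^q\varphi_q(x)\otimes\Q_{(q,\infty)} .
$$
In the compactly generated case its values are locally constant on $\R\setminus\Z$. In general,
$$
\Gamma_c((a,b),U(-))\simeq\colim_{q<b}\varphi_q[-1],
$$
which gives the formula for $\varphi$.

The same formula describes the dual functor $U^\vee:\Sh(\R)\to\cC^\vee$ on the generators $\Q_{(a,b)}$. Exhaust $(a,b)$ by intervals, each relatively compact in the next. The resulting transition maps are compact, and the formula shows that their images under $U^\vee$ are compact. Applying \eqref{eq compact} in both categories, we see that the right adjoint of $U^\vee$ preserves sums. Dualizing this adjunction gives a left adjoint to $U$.
\end{proof}

\subsection{Charts}

A \emph{chart} for $\cC$ is a bicontinuous functor $U:\cC\to\cB$ to a microlocal category. We will improve charts until one is an equivalence. Step~2 below adapts Mather's telescope for finitely dominated spaces \cite{Ma}.

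\begin{lemma}\label{lem suff}
A dualizable category $\cC$ satisfying {\rm(C)} and {\rm(F)} is microlocal. If it is compactly generated, it is Lagrangian.
\end{lemma}

\begin{proof}
In the compactly generated case, use only charts with Lagrangian target. Every construction below stays in this class. By Lemmas~\ref{lem count} and~\ref{lem nec}, charts are countable, and so are bicontinuous functors between microlocal categories.

\emph{Step 1: a chart with a left inverse.} Say that an endofunctor of $\cC$ \emph{extends} if it is isomorphic to $rU$ for some chart $U:\cC\to\cB$ and some countable $r:\cB\to\cC$. By Lemma~\ref{lem urysohn}, the functors $\varphi(-)\otimes y$ in (F) extend. Any two functors that extend do so on a common chart, namely the product.

We claim that any natural transformation $\alpha:r_0U\to r_1U$ extends after a change of chart. Let $\eta:\Id\to UU^\ell$ and $\varepsilon:U^\ell U\to\Id$ be the unit and counit. By the Attaching Lemma, $\cB'=\Alg(UU^\ell,\eta)$ is microlocal. The functor
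$$
U':\cC\to\cB',\qquad x\mapsto(Ux,Ux,U\varepsilon_x),
$$
is a chart. It satisfies $\pi U'=U$, where $\pi(F',F,f)=F$. Define $\tilde\alpha:r_0\pi\to r_1\pi$ as the composite
$$
r_0F\simeq r_0F'\xrightarrow{\ r_0\eta\ }r_0UU^\ell F'\xrightarrow{\ \alpha\ }r_1UU^\ell F'\xrightarrow{\ r_1f\ }r_1F .
$$
Naturality of $\alpha$ and the triangle identity give $\tilde\alpha U'\simeq\alpha$, proving the claim.

The cone of $\alpha$ now extends, by the cone of $\tilde\alpha$. A retract of $rU$ is the telescope of an idempotent $\alpha$, and it extends by the telescope of $\tilde\alpha$. Cones and telescopes of countable functors are countable. So (F) shows that the identity extends: there are a chart $U:\cC\to\cB$ and a countable $r$ with $rU\simeq\Id$.

\emph{Step 2: a fully faithful chart.} Define a countable endofunctor $\Theta$ of $\cB^{\N}$ by $\Theta(F)_i=UrF_{i+1}$. Let $\cB_1=\Alg(\Id\oplus\Theta,\eta)$, where $\eta$ is the first inclusion. It is microlocal, and its objects are sequences $F_i\in\cB$ with maps $UrF_{i+1}\to F_i$. The isomorphism $UrU\simeq U$ lifts the constant sequence $(Ux)_i$ to a chart $U_1:\cC\to\cB_1$.

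The complex $\Hom(U_1x,U_1y)$ is the limit of the tower whose transition maps are all
$$
\Hom(Ux,Uy)\xrightarrow{\ r\ }\Hom(x,y)\xrightarrow{\ U\ }\Hom(Ux,Uy).
$$
The composite in the other order is the identity. So the limit is $\Hom(x,y)$, and $U_1$ is fully faithful.

\emph{Step 3: cutting out the image.} The category $\Alg(U_1U_1^\ell,\eta)$, with $\eta$ the unit, is microlocal. In any of its objects $(F',F,f)$, the object $F'$ is a retract of $U_1U_1^\ell F'$. So $F'$ lies in the essential image of $U_1$, and $\eta_{F'}$ is invertible. This category is therefore the category of isomorphisms in $\cC$, which is equivalent to $\cC$.
\end{proof}

\subsection{Compact links}

To pass from $L$ to a compact link we add a variable, following Tamarkin \cite{T}, so that all singular covectors lie in a proper cone.

\begin{lemma}\label{lem link}
For any closed conic $L\subset T^*\R^n$ with $n\ge1$, there is a compact $\Lambda\subset J^1\R^n$ with $\Sh_L(\R^n)\simeq\Sh_\Lambda(\R^{n+1})_c$. If $L$ is a subanalytic Lagrangian, then $\Lambda$ lies in a countable union of isotropic submanifolds.
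\end{lemma}

\begin{proof}
\emph{Step 1: the extra variable.} Let $V=\R^n\times\R$, with points $(x,t)$ and covectors $\zeta=(\xi,\tau)$. Put $\gamma=\{t\ge|x|\}$. Regard $F\in\Sh(\R^n)$ as supported on $\{t=0\}$, and form the convolution $F*\Q_\gamma$. It vanishes for $t<0$ and restricts to $F$ at $t=0$. Its singular support lies in the cone $\gamma^\circ=\{\tau\ge|\xi|\}$.

If $F\in\Sh_L(\R^n)$, the estimate for proper pushforward places the nonzero singular covectors of $F*\Q_\gamma$ in
$$
L_1=\{((x,0)+w;\zeta)\mid(x;\xi)\in L,\ (w;\zeta)\in\ssupp(\Q_\gamma),\ \zeta\ne0\}.
$$
This set is closed away from the zero section. It is subanalytic and isotropic if $L$ is.

We claim that $F\mapsto F*\Q_\gamma$ identifies $\Sh_L(\R^n)$ with the category $\mathcal D$ of sheaves that vanish for $t<0$ and have nonzero singular covectors in $L_1$. Over $t>0$, the functor is the quantization of the geodesic flow, and $L_1$ is the trace of $L$ under that flow. By \cite[Ex.~3.11, Prop.~3.12]{GKS}, it identifies sheaves on $\R^n$ with nonzero singular covectors in $L$ with sheaves on $\{t>0\}$ with nonzero singular covectors in $L_1$.

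By (H1), both $F*\Q_\gamma$ and any $G\in\mathcal D$ are $*$-extensions from $\{t>0\}$. So the functor is fully faithful, and each $G\in\mathcal D$ equals $F*\Q_\gamma$ for some $F$ with nonzero singular covectors in $L$. If $x$ is not in the projection of $L$, then $G$ is locally constant near $(x,0)$, hence zero there. So $F$ vanishes near $x$. Thus $F\in\Sh_L(\R^n)$, proving the claim.

\emph{Step 2: shrinking to a cube.} Choose a basis of $V$ in the interior of $\gamma$, with coordinates $y_0,\dots,y_n$. Then $t$ is a positive combination of the $y_i$, and nonzero covectors in $\gamma^\circ$ have all components positive. Identify $V$ with the open cube $(0,1)^{n+1}\subset\R^{n+1}$ by $u_i=(1+e^{-y_i})^{-1}$. Objects of $\mathcal D$ have singular support in the orthant $\kappa$ spanned by the $du_i$.

Apply (H1) and (H2) to one facet at a time. They show that restriction is an equivalence from sheaves on $\R^{n+1}$, supported in the closed cube and with singular support in $\kappa$, to sheaves on the open cube with singular support in $\kappa$. The inverse is $*$-extension across the facets $u_i=0$ and $!$-extension across the facets $u_i=1$.

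Let $\Lambda$ be the closure of the union of the singular codirections of the extensions of objects of $\mathcal D$. It is compact. Its codirections lie in $\kappa$, so it lies in $J^1\R^n$. Over the open cube it is contained in $L_1$. It is empty over the interior of the facet $u_0=0$, because the adjacent part of the cube lies in $\{t<0\}$.

Now let $G\in\Sh_\Lambda(\R^{n+1})_c$. It is locally constant on the connected open set formed by the exterior of the cube, the interior of that facet, and $\{t<0\}$. Having compact support, it vanishes there. So $G$ is the extension of an object of $\mathcal D$, and the equivalence follows.

\emph{Step 3: the boundary.} Consider a point in the interior of a proper face, with normal coordinates $u_i$ for $i\in I$. In the coordinates $y$, the components of a nonzero covector in $\gamma^\circ$ have bounded ratios. Near our point, $dy_i/du_i$ tends to infinity exactly for $i\in I$. So for every $\delta>0$, sufficiently near the point, objects of $\mathcal D$ have singular support in the convex cone
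$$
\Big\{\sum_j\zeta_j\,du_j\in\kappa\ \Big|\ \zeta_j\le\delta\sum_{i\in I}\zeta_i\text{ for all }j\notin I\Big\}.
$$
By (H2), so do their extensions. Hence over the boundary, $\Lambda$ lies in the conormals of the faces. Over the open cube it lies in $L_1$. This proves the last assertion.
\end{proof}

\subsection{Mirror symmetry}\label{sect mirror}

\begin{proof}[Proof of Theorem~\ref{main thm}]
Given (1), let $L$ be the union of the cone on $\Lambda$ with the zero section over a closed ball containing the projection of $\Lambda$. This gives (2). The implication $(2)\Rightarrow(3)$ was recalled in Section~\ref{sect pattern}. Lemmas~\ref{lem nec}, \ref{lem suff} and~\ref{lem link} give $(3)\Rightarrow(4)\Rightarrow(2)\Rightarrow(1)$.

If $L$ is a subanalytic Lagrangian, then $\Sh_L(\R^n)$ is compactly generated \cite[\S4]{GPS}. The converse, and the assertion about $\Lambda$, are contained in Lemmas~\ref{lem suff} and~\ref{lem link}.
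\end{proof}

\begin{proof}[Proof of Corollary~\ref{main cor}]
Let $R$ be a dg algebra with countable cohomology. Its countable modules are those with countable cohomology, so $\Mod_R$ satisfies (C). Condition (F) says that the diagonal bimodule lies in the thick subcategory generated by tensor products over $\Q$ of a countable left module and a countable right module. This holds when $R$ is smooth.

By Lunts \cite[\S6]{Lu}, $\Coh(Y)$ has a classical generator with smooth endomorphism algebra. That algebra has countable cohomology, which settles the case of $\IndCoh(Y)$.

The category $\QCoh(Y)$ has a compact generator \cite{BV}, again with countable endomorphism cohomology, so it satisfies (C). Its continuous endofunctors are given by $\QCoh(Y\times Y)$, with the identity corresponding to $\mathcal O_\Delta$ \cite{BFN}. By \cite[\S6]{Lu}, $\Coh(Y\times Y)$ is classically generated by an external product of two bounded coherent complexes. These are countable objects of $\QCoh(Y)$, and $\mathcal O_\Delta$ is coherent. So (F) holds, and Theorem~\ref{main thm} applies.
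\end{proof}

\begin{remark}
Condition (F) does not follow from (C). Over the field $R=\Q(x_1,x_2,\dots)$ every module is free, so (F) would bound the projective dimension of the diagonal bimodule. But $R$ has nonzero Hochschild homology in every nonnegative degree. Hence $\Mod_R$ is not of the form $\Sh_L(M)$ for any manifold $M$.
\end{remark}

\begin{thebibliography}{FLTZ}

\bibitem[BC]{BC} S. Bai and L. C\^ot\'e, On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov, arXiv:2110.10663.

\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis and D. Nadler, Integral transforms and Drinfeld centers in derived algebraic geometry, J. Amer. Math. Soc. 23 (2010).

\bibitem[BV]{BV} A. Bondal and M. Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, Mosc. Math. J. 3 (2003).

\bibitem[E1]{E1} A. I. Efimov, K-theory and localizing invariants of large categories, arXiv:2405.12169.

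\bibitem[E2]{E2} A. I. Efimov, Wall finiteness obstruction for DG categories, preprint.

\bibitem[FLTZ]{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, A categorification of Morelli's theorem, Invent. Math. 186 (2011).

\bibitem[Fe]{Fe} S. Ferry, Homotopy, simple homotopy and compacta, Topology 19 (1980).

\bibitem[GS]{GS} B. Gammage and V. Shende, Mirror symmetry for very affine hypersurfaces, Acta Math. 229 (2022).

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, Microlocal Morse theory of wrapped Fukaya categories, Ann. of Math. 199 (2024).

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems, Duke Math. J. 161 (2012).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, {\sl Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer-Verlag (1990).

\bibitem[KNP]{KNP} A. Krause, T. Nikolaus and P. P\"utzst\"uck, {\sl Sheaves on manifolds}, lecture notes (2024).

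\bibitem[Kr]{Kr} H. Krause, Smashing subcategories and the telescope conjecture---an algebraic approach, Invent. Math. 139 (2000).

\bibitem[KSZ]{KSZ} C. Kuo, V. Shende and B. Zhang, On the Hochschild cohomology of Tamarkin categories, preprint (2023).

\bibitem[Ku]{Ku} T. Kuwagaki, The nonequivariant coherent-constructible correspondence for toric stacks, Duke Math. J. 169 (2020).

\bibitem[LS]{LS} O. Lazarev and Z. Sylvan, Prime-localized Weinstein subdomains, Geom. Topol. 27 (2023).

\bibitem[Lu]{Lu} V. Lunts, Categorical resolution of singularities, J. Algebra 323 (2010).

\bibitem[Ma]{Ma} M. Mather, Counting homotopy types of manifolds, Topology 4 (1965).

\bibitem[Mi]{Mi} B. Mitchell, Rings with several objects, Adv. Math. 8 (1972).

\bibitem[N1]{N1} D. Nadler, A combinatorial calculation of the Landau-Ginzburg model $M=\mathbb C^3$, $W=z_1z_2z_3$, arXiv:1507.08735.

\bibitem[N2]{N2} D. Nadler, Mirror symmetry for the Landau-Ginzburg $A$-model $M=\mathbb C^n$, $W=z_1\cdots z_n$, Duke Math. J. 168 (2019).

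\bibitem[RaS]{RaS} S. Ragimov and T. Schlank, The $\infty$-categorical reflection theorem and applications, preprint (2022).

\bibitem[RoS]{RoS} M. Robalo and P. Schapira, A lemma for microlocal sheaf theory in the $\infty$-categorical setting, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[T]{T} D. Tamarkin, Microlocal condition for non-displaceability, in {\sl Algebraic and analytic microlocal analysis}, Springer (2018).

\bibitem[Z]{Z} B. Zhang, Non-linear microlocal cut-off functors, arXiv:2406.02725.

\end{thebibliography}

\end{document}
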